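# Sharp non-uniqueness for the periodic generalized KdV equations below $H^{1/2}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a real polynomial of degree at least four. The equation $u_t+u_{xxx}=F(u)_x$ is known to be locally well-posed in $H^s(\mathbb T)$ for $s\ge\frac12$. We prove that for every $s<\frac12$, uniqueness fails for a dense set of data in $H^s$. The competing solutions are continuous functions and are strong $H^s$ limits of smooth solutions. Thus $s=\frac12$ is the exact threshold for well-posedness, even when only continuous dependence is required.

## 1. Introduction

Let $F$ be a real polynomial of degree $d\ge4$. We study real solutions of
$$u_t+u_{xxx}=F(u)_x,\qquad x\in\mathbb T=\mathbb R/2\pi\mathbb Z.\tag{1.1}$$

**Previous results.** Colliander, Keel, Staffilani, Takaoka and Tao [5] proved local well-posedness in $H^s$ for $s\ge\frac12$. Bao and Wu [1] proved global well-posedness for $F=u^4$ when $s\ge\frac12$, and for $F=u^5$ when $s>\frac59$. Molinet and Tanaka [12] proved uniqueness in all of $C_tH^s$ for $s>\frac12$.

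The index $\frac12$ has been called sharp because the solution map is not analytic below it [5]. That only rules out a contraction argument. The modified KdV equation ($d=3$) has the same obstruction at the same index. Nevertheless it is unconditionally well-posed for $s\ge\frac13$ [11], and its defocusing flow extends continuously to $L^2$ [9]. For $d\ge4$, well-posedness is known in certain Fourier–Lebesgue spaces not contained in $H^{1/2}$ [3].

Gismondi, Ma, Pathak and Radu [7] used convex integration to construct non-unique generalized solutions for $F=\pm u^d$ and $s<\frac12-\frac1d$. For these solutions $F(u)\notin C_tL^1$. They conjectured unconditional well-posedness for all $s\ge\frac12-\frac1d$ [7, Conjecture 1.1].

**New results.**

**Theorem 1.** *Let $d\ge4$ and $s<\frac12$. For a dense set of $u_0\in H^s(\mathbb T)$ there are $T>0$ and two distributional solutions*
$$u^\pm\in C([0,T];H^s)\cap C([0,T]\times\mathbb T)$$
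*of (1.1), with $u^\pm(0)=u_0$, such that:*

1. *each of $u^\pm$ is the limit, in both spaces, of smooth solutions of (1.1);*
2. *$|\widehat{u^+}(t_n,\xi_n)|\ne|\widehat{u^-}(t_n,\xi_n)|$ for some times $t_n\to0$ and integers $\xi_n$.*

*On every interval $[0,T']$ with $0<T'\le T$, the datum $u_0$ has continuum many solutions with property 1.*

By property 2, no renormalization by translations or Fourier phases restores uniqueness. Existence, in contrast, persists below the threshold.

**Theorem 2.** *There is $\sigma=\sigma(d)>0$ with the following property. Let $\frac12-\sigma\le s<\frac12$, and let smooth data converge to $u_0$ in $H^s$. Then their solutions exist on a common interval $[0,T]$, and a subsequence converges in $C([0,T];H^s)$ to a solution with datum $u_0$.*

Theorem 1, together with [5] and [1], gives the following.

**Corollary 3.** *If $s<\frac12$, the smooth solution map has no continuous extension from any nonempty open subset of $H^s$ to $C([0,T];\mathcal D')$, for any $T>0$. Hence (1.1) is locally well-posed in $H^s$ if and only if $s\ge\frac12$, and the equation with $F=u^4$ is globally well-posed if and only if $s\ge\frac12$. Conjecture 1.1 of [7] is false for every $d\ge4$.*

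We do not address global existence in the remaining ranges above $\frac12$.

**The mechanism.** For every $L$,
$$(3L+8)^3+(L-2)^3-(3L+7)^3-(L+7)^3=-182,$$
while the corresponding sum of first powers is $-8$. These four waves can therefore interact resonantly through the eighth Fourier mode of $F'''(u)$, which is absent when $d\le3$. At amplitude $L^{-s}$ the interaction rate is $L^{1-2s}$, which is unbounded when $s<\frac12$.

We use such resonances to embed in (1.1) an infinite chain of weakly coupled inverted pendula whose time scales are summable. A push at arbitrarily high frequency topples the chain in bounded time, and the sign of the push is remembered.

Resonant frequency sets were designed for a different purpose in [6]. The idea of an inverse cascade of errors is due to Lorenz [10], and lacunary data give non-uniqueness for Navier–Stokes in [4]. We also use frequency-dependent time intervals, as in [8].

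**Notation.** We write $\langle f\rangle$ for the mean, $\|f\|_{\mathcal A}=\sum|\hat f(\xi)|$, and $\mathcal L=\partial_t+\partial_x^3$. For dyadic $N\geq 1$, $P_N$ projects onto $N\le\max(|\xi|,1)<2N$. The number $\sigma>0$ is sufficiently small depending only on $d$. In exponents $C\sigma$, the constant $C$ depends only on $d$.

## 2. A priori estimates below $H^{1/2}$

For a smooth solution $u$, use the gauge of [13]: $v(t,x)=u\big(t,x-\int_0^t\langle F'(u)\rangle\big)$. Then $|\hat v|=|\hat u|$ and
$$\mathcal Lv=\partial_x\mathcal N,\qquad \mathcal N=F(v)-\langle F'(v)\rangle v.\tag{2.1}$$
A monomial of $F$ contributes to $\hat{\mathcal N}(\xi)$ a convolution over input frequencies with sum $\xi$. Each term carries the *weight* $1-\#\{\text{inputs equal to }\xi\}$.

Consider integer tuples with sum zero, ordered so that $|\xi_1|\ge\dots\ge|\xi_m|$, where $3\le m\le d+1$. Let $N_i$ be their dyadic sizes, with $N_i=1$ for $i>m$, and put $\Omega=\sum\xi_i^3$. Then $N_1\sim N_2$, and Newton's identity gives
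$$\Omega/3=-(\xi_1+\xi_2)(\xi_1\xi_2-e_2)+e_3,\tag{2.2}$$
where $e_2,e_3$ are the elementary symmetric functions of $\xi_3,\dots,\xi_m$. So every tuple can be assigned to one of three classes:

- **(A)** $|\Omega|\gtrsim N_1^2$;
- **(B)** $\xi_1+\xi_2\ne0$ and $N_3N_4N_5\gtrsim N_1^2$;
- **(C)** $\xi_1+\xi_2=0$, in which case $N_3\sim N_4$.

Suppose the tuple consists of $-\xi$ and the inputs of a term with nonzero weight, where $|\xi|\sim N$. In class (C) we then have $N_3\gtrsim N$. Indeed, if $-\xi$ is one of the two largest entries, then one input equals $\xi$, and so a second input must equal $\xi$ too. Therefore
$$N_3N_4N_5\gtrsim N^2\quad\text{for such terms in classes (B) and (C).}\tag{2.3}$$

Let $\|f\|_{X^b}=\|e^{t\partial_x^3}f\|_{H^b_tL^2_x}$ and $X=X^{1/2-\sigma}$. Sharp cutoffs to time intervals are uniformly bounded on $X$. Bourgain's estimate [2] states that $\|P_Nf\|_{L^6_{t,x}}\lesssim N^\epsilon\|f\|_{X^b}$ for $b>\frac12$ and $\epsilon>0$. Interpolating it with the Sobolev bound $N^{1/3}\|f\|_{X^{1/3}}$ gives the first inequality below. The other two are Sobolev embeddings.
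$$\|P_Nf\|_{L^6_{t,x}}\lesssim N^{C\sigma}\|f\|_X,\quad \|P_Nf\|_{L^{1/\sigma}_{t,x}}\lesssim N^{1/2}\|f\|_X,\quad \|f\|_{L_t^{1/\sigma}L^2_x}\lesssim\|f\|_X.\tag{2.4}$$

**Lemma 2.1.** *Let $f_i=P_{N_i}f_i$ be supported in a time interval $I$ with $|I|\le1$, and suppose $\|f_i\|_X\lesssim N_i^{-1/2}$. Put $\mathfrak d=\min_iN_i^{1/2}\|f_i\|_{L^2_{t,x}}$. Let $\chi$ be a bounded function on tuples, supported where $|\Omega|\ge\Omega_0\ge0$, and let $\mathcal I=\int\sum\chi\prod\hat f_i(t,\xi_i)\,dt$. Then*
$$|\mathcal I|\lesssim N_1^{C\sigma-1}(N_3N_4N_5)^{-1/2}\min(N_6^{-1},\mathfrak d,|I|,\Omega_0^{-1})^{1/50}.\tag{2.5}$$
*If $\chi$ is supported in class (A), then*
$$|\mathcal I|\lesssim N_1^{C\sigma-2}\min(N_3^{-1},|I|)^{1/50}.\tag{2.6}$$

*Proof.* By (2.4), $N_i^{1/2}\|f_i\|_{L^2}\lesssim|I|^{1/2-\sigma}$ for every $i$. Some factor has modulation $\gtrsim\Omega_0$, and that part of the factor obeys the same bound with $\Omega_0^{-1}$ in place of $|I|$. After this splitting we may take all space-time Fourier transforms nonnegative, drop $\chi$, and use Hölder's inequality.

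Factors not mentioned below are placed in $L^{1/\sigma}$, where they are $O(1)$. This raises the other exponents by $O(\sigma)$ and costs $N_1^{C\sigma}$.

If $m\ge6$, placing the six largest factors in $L^6$ gives the gain $N_6^{-1/2}$. Next consider the factor with smallest normalized $L^2$ norm. If it is among the five largest, place these in $L^5$ (or $L^m$ if $m<5$) and interpolate between $L^2$ and $L^6$. Otherwise place it and the five largest in $L^6$, and estimate it by interpolation between $L^2$ and $L^{1/\sigma}$. In either case we gain its normalized $L^2$ norm to a power at least $\frac1{10}-O(\sigma)$. This proves (2.5).

In class (A), place the factor with modulation $\gtrsim N_1^2$ in $L^2$, gaining $N_1^{-1+2\sigma}$. Place those of $f_1,f_2,f_3$ that remain in $L^4$ if there are two, and in $L^6$ if there are three. This gives $N_1^{C\sigma-2}N_3^{-1/2}$. Placing instead the two largest remaining factors in $L^4$, and interpolating with $L^2$, gives the power of $|I|$. ∎

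**Proposition 2.2.** *Let $u_0$ be smooth with $\|P_Nu_0\|_2\le A_0N^{-1/2+\sigma}$ for all $N$. The smooth solution exists on $[0,T_0]$, where $T_0=T_0(A_0,F)$. On this interval, with constants depending only on $A_0$ and $F$,*
$$\|P_Nv(t)\|_2\lesssim N^{-1/2+\sigma},\qquad\|1_{[0,T_0]}P_Nv\|_X\lesssim N^{-1/2+C\sigma}.\tag{2.7}$$
*Moreover, if $\omega$ is odd, $O(1)$-Lipschitz and vanishes on $|\xi|\le N$, then*
$$\Big|\sum_\xi\frac{\omega(\xi)}\xi\big(|\hat u(t,\xi)|^2-|\hat u_0(\xi)|^2\big)\Big|\lesssim N^{-61/60}.\tag{2.8}$$

*Proof.* Suppose the solution exists on $[0,T]$, $T\le1$. Let $\nu=C'\sigma$ with $C'=C'(d)$ large, and put
$$Y=\sup_N\ \sup_{I\subset[0,T],\,|I|\le N^{-\nu}}N^{1/2-\sigma}\|P_Nv\|_{X^{1/2+\sigma}(I)}.$$
Summing over intervals gives $\|1_{[0,T]}P_Nv\|_X\lesssim YN^{-1/2+\sigma+\nu}$.

*Step 1: the short-time norm.* We use the standard inequality
$$\|w\|_{X^{1/2+\sigma}(I)}\lesssim\|w\|_{L^\infty_IL^2}+\|1_I\mathcal Lw\|_{X^{-1/2+\sigma}}.$$
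Test (2.1) against a function of frequency $N$ and $X$ norm $N^{-1/2}$. We must then bound expressions $N^2|\mathcal I|$. For each dyadic block, split $I$ into $O((N_1/N)^\nu)$ intervals of length at most $N_1^{-\nu}$. By (2.3) and Lemma 2.1, the block contributes at most a constant times
$$(N_1/N)^{\nu-1}N_1^{C\sigma}\min(T,N_1^{-\nu})^{1/50}(1+Y)^d,$$
with $C$ independent of $C'$. For $C'$ large we can sum the blocks and obtain
$$Y\lesssim\sup_{N,t}N^{1/2-\sigma}\|P_Nv(t)\|_2+T^{1/100}(1+Y)^d.\tag{2.9}$$

*Step 2: the flux.* After symmetrization, the sum in (2.8) is a linear combination of time-integrated forms in $v$ with symbol $\mathfrak m=\sum\omega(\xi_i)$. This symbol vanishes unless $N_1\gtrsim N$, and $|\mathfrak m|\lesssim N_3$. We estimate each block, suppressing the factor $N_1^{C\sigma}(1+Y)^{d+1}$.

In class (A), (2.6) gives $N_1^{-51/50}$. In class (B), (2.5) gives the same bound if $N_5\ge N_1^{0.7}$ or $|\Omega|\ge N_1$. In the rest of class (B), use
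$$\Omega=-3(\xi_1+\xi_2)(\xi_1+\xi_3)(\xi_2+\xi_3)+O(N_1^2N_5).$$
It shows that the four largest entries cancel in pairs up to $O(N_1^{0.9})$. Hence $|\mathfrak m|\lesssim N_1^{0.9}$, and the block is $O(N_1^{-1.1})$. In class (C) we have $|\mathfrak m|\lesssim N_5$, and $\mathfrak m=0$ unless $N_3\gtrsim N$. So (2.5) gives $N_1^{-1}N^{-1/2}$.

Each block is also $O(T)$, by placing the two largest factors in $L^2_x$ and the others in $\mathcal A$. Take the geometric mean, with weight $1/1000$ on this last bound, and sum. This proves (2.8) with constant $CT^{1/1000}(1+Y)^{d+1}$. Choosing $\omega(\xi)/\xi$ to be a cutoff gives, with the same constant,
$$\sum_{|\xi|\ge2N}|\hat u(t,\xi)|^2\le\sum_{|\xi|\ge N}|\hat u_0(\xi)|^2+O(N^{-61/60}).\tag{2.10}$$

*Step 3: closing.* By (2.9), (2.10) and conservation of the $L^2$ norm,
$$Y\lesssim A_0+T^{1/2000}(1+Y)^{d+1}.$$
For a smooth solution, $Y$ is continuous in $T$ and $Y(0+)\lesssim A_0$. Hence $Y\lesssim A_0+1$ for $T\le T_0$.

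Finally, (2.10) bounds the $H^{1/2+1/200}$ norm, and hence the $L^\infty$ norm, in terms of the smooth datum. Energy conservation then bounds the $H^1$ norm. The $H^1$ local theory with persistence of regularity [13, 5] continues the solution to $T_0$. ∎

*Proof of Theorem 2.* By (2.10), the $H^s$ tails of the solutions are uniformly small. Since $H^s\subset L^d$, the equation gives $|\partial_t\hat u(t,\xi)|\lesssim(1+|\xi|)^3$. Arzelà–Ascoli gives a convergent subsequence, and the same embedding lets us pass to the limit in $F(u)$. ∎

## 3. The background and the frequencies

It suffices to prove Theorem 1 for $\frac12-\sigma<s<\frac12$. Fix a nonconstant real trigonometric polynomial $g_0$ with $\langle F'''(g_0)\rangle\ne0$. Such functions are dense, as one sees by adding small constants. We construct $u_0$ arbitrarily close to $g_0$.

Fix a prime $q>\max(13,d\deg g_0)$ and a power of three $r>100dq$. For small $\epsilon_1>0$ and $0<\epsilon_2\le\epsilon_1^2$, put
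$$g_1=g_0+\epsilon_1F^{(4)}(g_0)\cos 8qx,\qquad g_2=g_1+\epsilon_2F^{(4)}(g_1)\cos\big(q(r^2-1)x\big).$$
Let $c_\eta$ be the Fourier coefficients of $c=F'''(g_2)/6$.

If $g$ is a nonconstant trigonometric polynomial and $\eta>d\deg g$, then the $\eta$-th coefficient of $F'''(g+\epsilon F^{(4)}(g)\cos\eta x)$ is $\frac\epsilon2\langle F^{(4)}(g)^2\rangle+O(\epsilon^2)$. The mean here is positive because $d\ge4$. Consequently
$$\begin{gathered}|c_0|\sim1,\qquad|c_{8q}|\sim\epsilon_1,\qquad|c_{q(r^2-1)}|\sim\epsilon_2,\\ \sum_{|\eta|>r}|c_\eta|\lesssim\epsilon_2,\qquad c_\eta=0\ \text{ for }|\eta|>r^3.\end{gathered}\tag{3.1}$$

Let $R_j=3$ for even $j$ and $R_j=r$ for odd $j$. Starting from a large integer $k_0$, define integers
$$2k_{j+1}+q=R_j(2k_j-qR_j^2),\qquad k_j^+=k_j+q,\qquad k_j^-=k_j-qR_j^2.\tag{3.2}$$
We call $k_j^+,k_j,k_j^-$ *active*. Put
$$\alpha=\frac{q(r^3+28r+1)}{2(3r-1)},\qquad\lambda=k_0-\alpha,\qquad L_j=\lambda R_0\cdots R_{j-1}.$$
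Then $k_{2n}=L_{2n}+\alpha$ and $k_{2n+1}=3k_{2n}-14q$. So the differences between the active frequencies and their centres $L_j$ take finitely many values.

Since $27(r^3+28r+1)\equiv280 \pmod{3r-1}$ and $3r-1>280q$, the number $\lambda$ is not an integer. Its denominator is prime to $3$. Hence
$$\operatorname{dist}\big(\{\lambda3^n:n\in\mathbb Z\},\{1,2,3,\dots\}\big)>0.\tag{3.3}$$

Choose $k_0$ so that some prime $\mathfrak p>r^3$ divides the numerator of $\lambda$ exactly once. With $\kappa=1/200$, define the *zones*
$$Z_j=\{\xi\in\mathbb Z:|\xi-L_j|\le L_j^{1-\kappa}\},\qquad Z=\bigcup_j(Z_j\cup-Z_j).$$
Take $k_0$ so large that $Z_j$ contains its three active frequencies and lies in $[0.9L_j,1.1L_j]$. *Cell $n$* is $Z_{2n}\cup Z_{2n+1}$.

For $\xi,\xi'\in Z_j$ and $\zeta,\zeta'\in Z_l$, write
$$\eta=\xi-\xi'-\zeta+\zeta',\qquad\Omega_4=\xi^3-\xi'^3-\zeta^3+\zeta'^3.$$
When $j\ne l$, we call the quadruple a *resonance* if
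$$\frac{\xi+\xi'}{L_j}=\frac{\zeta+\zeta'}{L_l},\qquad L_j^2(\xi-\xi')=L_l^2(\zeta-\zeta')\ne0.\tag{3.4}$$
Either pair determines the other. If $j>l$, $R=L_j/L_l$ and $a=\xi-\xi'$, then
$$\zeta-\zeta'=aR^2,\qquad|\eta|=|a|(R^2-1),\qquad|\Omega_4|=|a|^3(R^6-1)/4\le|\eta|^3.\tag{3.5}$$
By (3.2), the pairs $\{k_j,k_j^-\}$ and $\{k_{j+1}^+,k_{j+1}\}$ form a resonance. We call it *link $j$*.

**Lemma 3.1.** *The following hold in all sufficiently high zones.*

1. *A resonance with at least three active entries is a link.*
2. *A resonance inside one cell, with $|\eta|\le r$ and at least two active entries, is a link.*
3. *Suppose all four entries lie in $Z_j$, $\{\xi,\zeta'\}\cap\{\xi',\zeta\}=\emptyset$, $|\eta|\le r^3$ and $|\Omega_4|\le L_j^{1/2}$. Then at most one of the four entries is active.*

*Proof.* For parts 1 and 2 take $j>l$. Suppose first that the lower pair is active. Its difference is $q$, $qR_l^2$ or $q(R_l^2+1)$, and is divisible by $R^2$. This forces the difference $qR_l^2$ and $R=R_l$, so the resonance is a link.

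*Part 1.* We may now assume that $\xi,\xi',\zeta'$ are active. By (3.2), $3\nmid k_i$ for $i\ge1$. Hence $R_{j-1}$ is the exact power of $3$ dividing $2k_j+q$. The sum $\xi+\xi'$ is one of
$$2k_j+q,\qquad 2k_j-qR_j^2,\qquad 2k_j+q-qR_j^2.$$
Since $R_j^2\ne R_{j-1}$, none of these is divisible by $3R_{j-1}$. As $R$ divides $\xi+\xi'$, we get $l=j-1$. Then
$$|a|R^3=|\xi+\xi'-2R\zeta'|\le|a|+q(R^3+1)+2qR^3.$$
Thus $|a|<4q$, so the upper pair is $\{k_j^+,k_j\}$ and the resonance is a link.

*Part 2.* Here $j=2n+1$ and $|a|\le r/8$. If the upper pair is active, it must be $\{k_j^+,k_j\}$. Otherwise we may assume that $\zeta'$ and one upper entry are active. The upper entries are $3\zeta'+13a$ and $3\zeta'+14a$, and neither can be $k_j^-$ because $|a|\le r/8$. According as $\zeta'=k_{2n}^+,k_{2n},k_{2n}^-$, one of $13a,14a$ therefore lies in
$$\{-17q,-16q\},\qquad\{-14q,-13q\},\qquad\{13q,14q\}.$$
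Since $q>13$ is prime, the first case is impossible, and the others give $a=-q$ and $a=q$. In both cases $\zeta$ is active too.

*Part 3.* With $S=\xi'+\zeta$, $\Delta=\xi'-\zeta$ and $\Delta'=\xi-\zeta'$,
$$4\Omega_4=3(S+\eta)(\eta S+\Delta'^2-\Delta^2)+3\eta\Delta^2+\eta^3.\tag{3.6}$$
If $\eta=0$, this forces $\Delta'=\pm\Delta$, contrary to disjointness. So $\eta\ne0$. If each of $\{\xi,\zeta'\}$ and $\{\xi',\zeta\}$ has an active entry, then $\Omega_4=3\eta L_j^2+o(L_j^2)$, which is impossible.

By symmetry it remains to treat active $\xi',\zeta$. Then $\Delta$ is bounded, and (3.6) forces
$$\Delta'^2=\Delta^2-\eta S=-2\eta\lambda3^n+C_*,$$
where $L_j=\lambda3^n$ and $C_*$ belongs to a fixed finite set of rationals. If $C_*=0$, the right side has $\mathfrak p$-adic valuation one and is not a square. If $C_*\ne0$, write $3^n$ as a cube times $1$, $3$ or $9$. By Siegel's theorem [14], an equation $y^2=\alpha_1x^3+\alpha_2$ with nonzero rational coefficients has finitely many integer solutions. So $j$ is bounded. ∎

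## 4. Reduction to a lattice system

Let $1<\rho<3^{1-2s}<2$ and $\gamma_j=\rho^{\lfloor j/2\rfloor}$. For $\xi\in Z_j$ define $b_\xi$ by
$$\hat v(t,\xi)=e^{i\xi^3t}(\gamma_j/L_j)^{1/2}b_\xi(t).$$
We consider the smooth data
$$u(0)=g_2+\sum_{j=2n_0}^{2M+1}\ \sum_{\xi\in Z_j\text{ active}}2\operatorname{Re}\big[(\gamma_j/L_j)^{1/2}b_\xi(0)e^{i\xi x}\big],\qquad|b_\xi(0)|\le2.\tag{4.1}$$
Since $\sum_jL_j^s(\gamma_j/L_j)^{1/2}<\infty$, Proposition 2.2 applies uniformly. All constants in this section are independent of $n_0$, $M$ and $b(0)$.

Let $\Sigma$ consist of $[-r^3,r^3]$, all active frequencies, and their negatives. Apply (2.8) with
$$\omega(\xi)=\operatorname{sgn}(\xi)\min\big(\operatorname{dist}(\xi,\Sigma),(|\xi|-N/2)_+\big).$$
The initial sum vanishes. For large $N$ we have $\omega(\xi)/\xi\gtrsim N^{-\kappa}$ when $N\le|\xi|<2N$ and $\xi\notin Z$. Since $3\kappa<1/60$, this gives the first bound below. The second follows from it, (2.7) and Cauchy–Schwarz.
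$$\|\widehat{P_Nv}(t)\|_{\ell^2(\mathbb Z\setminus Z)}\lesssim N^{-1/2-\kappa},\qquad\|P_Nv(t)\|_{\mathcal A}\lesssim N^{-\kappa/3}.\tag{4.2}$$
Taking instead $\omega(\xi)/\xi$ to be a cutoff at scale $L_j$ that isolates $\pm Z_j$, we get
$$\|b(t)\|_{\ell^2(Z_j)}\le4\quad\text{for all large }j.\tag{4.3}$$

For $\xi\in Z_j$ define
$$\Phi_\xi(b)=-3i\gamma_jc_0|b_\xi|^2b_\xi+6i\sum_{l\ne j}\gamma_l\frac{L_j}{L_l}\sum_{(3.4)}c_\eta\,b_{\xi'}b_\zeta\overline{b_{\zeta'}}.\tag{4.4}$$
Let $Z_j'$ be the set of inactive frequencies in $Z_j$.

**Proposition 4.1.** *Let $0<\tau<1$. If $n_0$ is large and $T$ is small, there is a $C^1$ function $b^\sharp$ on $[0,T]$ with $b^\sharp(0)=b(0)$ and $\|b^\sharp-b\|_{\ell^2(Z_j)}\le\tau$ for all $j$, such that*
$$\|\dot b^\sharp-\Phi(b^\sharp)\|_{\ell^2(Z_j)}\le C\gamma_j\big(\|b^\sharp\|^2_{\ell^2(Z_j')}+\tau\big)\qquad(j\ge2n_0).$$
*The constant $C$ is also independent of $\epsilon_2$, $\rho$ and $\tau$.*

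*Proof.* Put $N=L_j$, $H=N^{\kappa/10}$ and $H_1=H^{\kappa/2}$. Split $v=\ell+h$, where $\ell$ contains the frequencies $|\xi|\le H$. Call a term *negligible* if its time-integrated contribution to $e^{-i\xi^3t}\hat v(t,\xi)$ is $O(N^{-1/2-\sigma})$ in $\ell^2(Z_j)$. We sort the terms of (2.1) by the number $p$ of inputs taken from $h$. Terms with $p=0$ do not reach $Z_j$.

*Step 1: $p=1$.* This term is $\partial_x(G_xh)$, where $G=\partial_x^{-1}(F'(\ell)-\langle F'(\ell)\rangle)$. Let $\mathcal R$ be the part of $\mathcal N$ with $p\ge2$. At frequencies $\sim N$ we have $\mathcal L\partial_x^{-1}h=G_xh+\mathcal R$, and therefore
$$3\partial_x(G_xh)=\mathcal L(G\partial_x^{-1}h)-(\mathcal LG)\partial_x^{-1}h-G\mathcal R-GG_xh.$$
In $\mathcal A$, the functions $G,G_x$ are $O(1)$, and $\mathcal LG,\partial_t(GG_x)$ are $O(H^3)$. So the first two terms on the right contribute $O(H^3N^{-3/2+\sigma})$.

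The third contributes $O(N^{-1/2+\sigma}H^{-\kappa/3})$. To see this, place the largest input of $\mathcal R$ in $L^2$ and apply (4.2) to a second high input.

In the fourth term, $GG_x$ has mean zero and frequencies $O(H)$, so each phase $\xi^3-(\xi-\eta)^3$ has size $\gtrsim N^2$. Also $\mathcal Lh$ is $O(N^{1/2+\sigma})$ in $L^2$ at frequencies $\sim N$. Integration by parts in time gives $O(N^{-3/2+\sigma})$. All four terms are negligible.

*Step 2: $p=2$ and $p\ge4$.* For any $p\ge2$, test against a free solution of $L^2$ norm $N^{-1/2}$, cut off to $[0,t]$. By (2.3), (2.7) and Lemma 2.1, a dyadic block contributes $O(N^{-1/2}N_1^{C\sigma}N/N_1)$. As $\sigma$ is small, any further gain of a fixed power of $N$ makes the sum negligible. Lemma 2.1 supplies such a gain for every collection of terms of the following kinds:

- terms in class (A), because $N_3\gtrsim H$;
- terms with a high input outside $Z$, because $\mathfrak d\lesssim H^{-\kappa}$ by (4.2);
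- terms with $|\Omega|\ge H$, or $N_6\ge H_1$, or $N_3N_4N_5\ge H_1N^2$.

If $p=2$, then $N_3N_4N_5\lesssim NH^2$. By (2.3), every such term is in class (A).

Let $p\ge4$, so that $N_5\gtrsim H$. In class (C), $N_3N_4N_5\gtrsim HN^2$, so these terms are negligible. Any remaining term is in class (B) and satisfies
$$N_1^2\lesssim N_3N_4N_5\lesssim H_1N_1^2,\qquad N_6<H_1,\qquad|\Omega|<H.$$
Then (2.2) gives
$$\xi_1+\xi_2=\frac{\xi_3\xi_4\xi_5}{\xi_1\xi_2}\big(1+O(H_1/H)\big)=O(H_1).$$
Each of $|\xi_1|,\dots,|\xi_5|$ lies in $\lambda3^{\mathbb Z}$ up to relative error $O(H^{-\kappa})$. So the positive integer $|\xi_1+\xi_2|$ is within $O(H_1H^{-\kappa})=o(1)$ of $\lambda3^{\mathbb Z}$. This contradicts (3.3), so no such term remains.

*Step 3: $p=3$.* Summing over the low inputs produces the coefficients $\tilde c_\eta(t)$ of $\tilde c=F'''(\ell)/6$, with $|\eta|\le dH$. By the list in Step 2, we need only keep terms whose four high entries, including $-\xi$, lie in $Z$ and have sum of cubes at most $H^4$ in absolute value.

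If two of these entries cancel, then so do the other two, and $\eta=0$. The weight is then nonzero only for the inputs $\xi,\xi,-\xi$. These give $-3i\xi\tilde c_0|\hat v(\xi)|^2\hat v(\xi)$.

Otherwise the weight is $1$ and the tuple is in class (B). Since $N_5\lesssim H$, all four entries have size $\gtrsim N_1/H$. Replace them by their signed centres $\pm L_i$. The sum of the centres is $O(N_1^{1-\kappa})$ and is an integer multiple of the smallest one, so it vanishes. Since $H^3\ll N_1^\kappa$, the sum of their cubes vanishes for the same reason. The centres therefore cancel in pairs. Thus the inputs are $\xi',\zeta,-\zeta'$, with $\xi'\in Z_j$ and $\zeta,\zeta'\in Z_l$ for some $l$.

Suppose $l\ne j$. Let $R\ge3$ be the ratio of the centres, and let $a,a'$ be the differences of the upper and lower pairs. From $|\Omega_4|\le H^4$ we get $a'=aR^2(1+O(N^{-\kappa/2}))$. Since $|a'-a|=|\eta|\lesssim H$, it follows that $|a|R^2\lesssim H$, and hence $a'=aR^2$ exactly. The identity $4(x^3-y^3)=3(x-y)(x+y)^2+(x-y)^3$ then forces the first equation of (3.4). Conversely, by (3.5), every resonance with $|\eta|\le dH$ is kept. Each occurs with six orderings of its inputs. For fixed $l$ and $\eta$, any entry determines the other three, so the trilinear sum has norm at most $1$ on $\ell^2$.

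Suppose $l=j$. For fixed $\eta$, (3.6) shows that the pairs $\{\xi',\zeta\}$ and $\{\xi,\zeta'\}$ determine each other. By Cauchy–Schwarz the trilinear sum has norm at most $2$ on $\ell^2$.

*Step 4: distant zones.* We claim that if $R$ is a power of $3$ and $Q=R^2-1>0$, then
$$\sum_{a\ne0}|\tilde c_{aQ}(t)|\lesssim Q^{-1/2-\kappa/7}.\tag{4.5}$$
We may assume $Q$ is large. Expand $\tilde c$ in products of coefficients of $v$, and fix all inputs except the largest. The largest, $\xi_1$, lies in one residue class modulo $Q$ and has dyadic size $N'\gtrsim Q$. By Cauchy–Schwarz, (2.7) and (4.2), its sum at that size is
$$\lesssim N'^{-1/2+\sigma}+Q^{-1/2}N'^{-\kappa/3},$$
where the first term is needed only for $\xi_1\in Z$. The other inputs are summed in $\mathcal A$.

The second term is always acceptable. The first is acceptable if $N'\ge Q^{1+\kappa/2}$. It is also acceptable if another input exceeds $Q^{1/2}$, since (4.2) then gains $Q^{-\kappa/6}$. In the remaining case $\xi_1\in Z$, $\xi_1=aQ+O(Q^{1/2})$ and $N'<Q^{1+\kappa/2}$. Dividing by $R^2$ puts $|a|$ within $o(1)$ of $\lambda3^{\mathbb Z}$, contrary to (3.3). This proves (4.5).

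*Step 5: freezing the coefficients.* Relative to $\gamma_j$, the factor $\gamma_lL_j/L_l$ is at most $R$. By (4.3) and (4.5), the sum over $l$ therefore converges uniformly, with tails that are small independently of $j$ and $t$.

By (4.2) and the equation, $\|\tilde c(t)-c\|_{\mathcal A}\to0$ as $n_0\to\infty$ and $t\to0$, uniformly for $j\ge2n_0$. So, with total error at most $\tau\gamma_j$ in the equation for $b$, we may replace $\tilde c$ by $c$ and $\xi/L_j$ by $1$. In the terms with $l\ne j$ we may also replace $e^{-i\Omega_4t}$ by $1$, using (3.1) and (3.5).

What remains is $\Phi(b)$ together with the non-diagonal terms having $l=j$. By Lemma 3.1(3), each of the latter has at least two inactive inputs. Their sum is thus $O(\gamma_j\|b\|^2_{\ell^2(Z_j')})$.

Define $b^\sharp$ by subtracting the negligible contributions from $b$, and put $b^\sharp=b$ for $j<2n_0$. The difference is $O(L_j^{-\sigma})\le\tau$. Replacing $b$ by $b^\sharp$ in the remaining terms costs $O(\tau\gamma_j)$. ∎

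## 5. A chain of inverted pendula

From now on, constants are independent of $n,M,\epsilon_2,\rho$ and $\tau$. On cell $n$ set $B=e^{3ic_0\rho^nt}b^\sharp$. This only adds $3ic_0\rho^nB$ to the vector field $\Phi$.

By (3.5), resonances between different cells have $|\eta|>r$, and those between nonadjacent cells have $|\eta|>r^3$. By (3.1), only adjacent cells interact, and they do so through cubic maps of norm $O(\epsilon_2\rho^n)$.

By Lemma 3.1(1), the vector field preserves the space of states supported on active frequencies, and only the links couple modes there. Write $B_\xi=\sqrt{I_\xi}e^{i\theta_\xi}$ and
$$\mathcal M_j=c_{q(R_j^2-1)}B_{k_j^-}B_{k_{j+1}^+}\overline{B_{k_j}B_{k_{j+1}}}.$$
On that space the vector field reads
$$\dot I_\xi=\sum\pm12\Gamma\operatorname{Im}\mathcal M_j,\qquad\dot\theta_\xi=3c_0\rho^n(1-I_\xi)+\frac6{I_\xi}\sum\Gamma\operatorname{Re}\mathcal M_j.\tag{5.1}$$
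The sums run over the links $j$ containing $\xi$. The sign is $+$ for $k_j^-,k_{j+1}^+$ and $-$ for $k_j,k_{j+1}$. The factor $\Gamma$ equals $\gamma_{j+1}/R_j$ for $\xi\in Z_j$, and $\gamma_jR_j$ for $\xi\in Z_{j+1}$.

**An equilibrium.** Each $k_j^-$ belongs to exactly one link. So we can choose phases, the same in every cell, that make each $\mathcal M_j$ real with $c_0\mathcal M_j<0$. Then $\dot I=0$. For amplitudes independent of $n$, the conditions $\dot\theta=0$ are six equations which are $O(\epsilon_1)$ smooth perturbations of $I_\xi=1$. The implicit function theorem gives an equilibrium $B^*$ of the infinite chain, the same in every cell, with $I_\xi^*=1+O(\epsilon_1)$.

**Linearization.** Let $w^n=B-B^*$ on cell $n$. On active modes use the real linear coordinates $w_\xi=B_\xi^*\big(J_\xi/(2I_\xi^*)+i\vartheta_\xi\big)$. List these modes in the order $k_{2n}^+,k_{2n},k_{2n}^-,k_{2n+1}^+,k_{2n+1},k_{2n+1}^-$, and put
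$$\begin{aligned}\mathbf e&=(0,-1,1,1,-1,0),&\mathbf h&=(0,-4,4,36,-36,0),\\ \mathbf e'&=(1,-1,0,0,0,0),&\mathbf h'&=(0,0,0,0,-12,12).\end{aligned}$$
Up to terms $O(\epsilon_2)(\|w^n\|+\|w^{n-1}\|)$, the linearization of (5.1) is
$$\begin{aligned}\rho^{-n}\dot J^n&=a(\mathbf e\cdot\vartheta^n)\mathbf h+a'(\mathbf e'\cdot\vartheta^{n+1})\mathbf h',\\ \rho^{-n}\dot\vartheta^n&=DJ^n+a'D'J^{n+1}.\end{aligned}\tag{5.2}$$
Here $a=\mathcal M^*_{2n}$ and $a'=\rho\mathcal M^*_{2n+1}/r$. The matrices satisfy $D=-3c_0\,\mathrm{Id}+O(\epsilon_1)$ and $D'=O(1)$, uniformly for small $\epsilon_1$. By Lemma 3.1(2), the linearization on inactive modes is the rotation $\rho^{-n}\dot w=3ic_0w$, up to couplings of size $O(\epsilon_2)$.

Let $\mathsf A$ be the single-cell operator given by (5.2) with $a'=0$, together with this rotation. Since $\mathbf e\cdot\mathbf h=80$ and $ac_0<0$, we can define $\mu>0$ by
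$$\mu^2=a\,\mathbf e\cdot D\mathbf h\sim\epsilon_1.$$
Define a vector $E$, in the coordinates $(J,\vartheta)$, and a linear functional $y$ by
$$E=(\mu\mathbf h,D\mathbf h),\qquad y(w)=\frac{\mu\,\mathbf e\cdot\vartheta+\mathbf e\cdot DJ}{2\mu\,\mathbf e\cdot D\mathbf h}.$$
Then $\mathsf AE=\mu E$, $y\circ\mathsf A=\mu y$ and $y(E)=1$.

Inserting $w^{n+1}=E$ in the coupling terms of (5.2) and applying $y$ gives $\mu\varepsilon$, where
$$\varepsilon=\frac{a'\big[(\mathbf e'\cdot D\mathbf h)(\mathbf e\cdot D\mathbf h')+\mu^2\,\mathbf e\cdot D'\mathbf h\big]}{2\mu^2\,\mathbf e\cdot D\mathbf h}.$$
The bracket equals $432c_0^2+O(\epsilon_1)$. Both $a'$ and $\mathbf e\cdot D\mathbf h$ have the sign of $-c_0$. **We now fix $\epsilon_1$ small.** Then $\varepsilon>0$ and $\varepsilon\sim\epsilon_2$.

On $\ker y$, the quantity $\mathbf e\cdot\vartheta$ decays like $e^{-\mu t}$ under $e^{t\mathsf A}$. Hence $J$ stays bounded and $\vartheta$ grows at most linearly. So
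$$z(w)=\sup_{t\ge0}e^{-\mu t/4}\|e^{t\mathsf A}(w-y(w)E)\|$$
is a seminorm with $|y(w)|+z(w)\sim\|w\|$ and $z(e^{t\mathsf A}w)\le e^{\mu t/4}z(w)$.

Put $y_n=y(w^n)$, $z_n=z(w^n)$ and $W_n=|y_n|+z_n$, and use $\mu t$ as the time variable. By (4.3), Proposition 4.1 and Taylor expansion at $B^*$, there is a constant $C_0$ such that $W_n\le C_0$ and, for $n>n_0$ and almost every time,
$$\begin{aligned}|\rho^{-n}\dot y_n-y_n-\varepsilon y_{n+1}|&\le C_0\big[W_n^2+\varepsilon(W_{n-1}+W_n+z_{n+1}+W_{n+1}^2)+\tau\big],\\ \rho^{-n}\dot z_n-\tfrac14z_n&\le C_0\big[W_n^2+\varepsilon(W_{n-1}+W_n+W_{n+1})+\tau\big].\end{aligned}\tag{5.3}$$

## 6. Propagation of the sign

Once a cell has left the equilibrium, we know only that it is bounded. The next lemma shows that this is enough. Adjacent cells have nearly equal growth rates, so the signal passed on during the linear phase outweighs all later forcing.

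**Lemma 6.1.** *Given $C_0$, choose successively $\delta>0$ small, any $\rho\in(1,1+\delta^2]$, $\varepsilon>0$ small, and $\tau>0$ small. Put*
$$K=\frac\delta{\rho-1},\qquad\Lambda=\log\frac1\varepsilon,\qquad T_n=\Lambda\sum_{l\ge n}\rho^{-l}.$$
*Suppose that Lipschitz functions $y_n$ and $z_n\ge0$ satisfy (5.3) on $[0,T]$, with $W_n\le C_0$ and $W_{n_0}\le\tau$. Suppose that initially $y_M=K\varepsilon$, $z_M=0$, and $W_n=0$ for $n_0\le n<M$.*

*If $n_0+1<n\le M$ and $T_n\le T$, then there is $t_n\le T_n$ such that*
$$y_n(t_n)=\delta,\qquad\text{and}\qquad-\delta^2\le y_n\le\delta,\quad z_n\le C\delta^2\quad\text{on }[0,t_n].$$
*The constant $C$ depends only on $C_0$.*

*Proof.* Implicit constants depend only on $C_0$, and $o(1)$ refers to $\varepsilon\to0$ with $\delta,\rho$ fixed. Put $\iota=\log\rho$ and $\varphi(x)=\int_0^x\rho^{-x'/4}dx'$. This function is bounded and concave. It satisfies $\varphi(x)<x$ for $x>0$, and $\varphi(x)\ge x-\iota/2$ on $[0,2]$. We require $\tau\le\varepsilon^{1+\varphi(\infty)}$.

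Set $t_{M+1}=0$. We show by downward induction that at time $t_{n+1}$,
$$\tfrac12K\varepsilon\le y_n\le2K\varepsilon,\qquad z_n\le y_n,\qquad W_{n-i}\le\varepsilon^{\varphi(i+1)}\quad(1\le i\le n-n_0).\tag{6.1}$$
This holds for $n=M$. Assume it for $n$, and use $\rho^n(t-t_{n+1})$ as the new time $t$.

*Cell $n$.* While $K\varepsilon/2\le y_n\le\delta$ and $z_n\le y_n$, all coupling and error terms for this cell are $O(y_n^2+\varepsilon)$. This is $O(\delta y_n)$, because $K\ge1/\delta$. Hence $\dot y_n\ge\frac34y_n$, and the inequality $z_n\le y_n$ persists. Let $\Theta$ be the time at which $y_n$ reaches $\delta$. The integral of $y_n+\varepsilon/y_n$ up to that time is $O(\delta)$, so
$$y_n(t)=y_n(0)e^t(1+O(\delta)),\qquad z_n(t)\lesssim y_n(0)e^{t/4}+y_n(t)^2.\tag{6.2}$$
Thus $e^\Theta\sim(\rho-1)/\varepsilon$. In particular $\Theta\le\Lambda$, and $\Theta\to\infty$ as $\varepsilon\to0$. Put $t_n=t_{n+1}+\rho^{-n}\Theta\le T_n$.

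*Lower cells.* Let $U_i(t)=\varepsilon^{\varphi(i+1-t/\Lambda)}$. By (6.2), $W_n\lesssim KU_0$. For $i\ge1$ and $0\le t\le\Lambda$,
$$\dot U_i\ge\rho^{-i/2}U_i,\quad U_{i+1}\le U_i\le\varepsilon^{\varphi(1)},\quad\varepsilon U_{i-1}\le\varepsilon^{1-\varphi(1)}U_i,\quad\tau\le\varepsilon U_i.$$
As long as $W_{n-i}\le U_i$ for all $i\ge1$, (5.3) gives, uniformly for $1\le i<n-n_0$,
$$\dot W_{n-i}\le\rho^{-i}(1+o(1))U_i<\dot U_i.$$
The bound for cell $n_0$ holds by hypothesis. So $W_{n-i}\le U_i$ throughout $[0,\Theta]$. Since $U_i(\Theta)\le\varepsilon^{\varphi(i)}$, the last condition in (6.1) passes to the next stage.

*Cell $n-1$.* We have $U_1\le\varepsilon^{2-\iota/2}e^t$. Therefore
$$W_{n-1}^2+\varepsilon(W_{n-1}+W_{n-2})+\tau\lesssim\varepsilon^{\varphi(1)}U_1=o(\varepsilon^2e^t).$$
Substituting this and (6.2) into (5.3) gives
$$\begin{aligned}\rho\dot y_{n-1}&=y_{n-1}+\varepsilon y_n(0)\big[e^t(1+O(\delta))+O(e^{t/4})\big],\\ \rho\dot z_{n-1}&\le\tfrac14z_{n-1}+C\varepsilon y_n(0)e^t.\end{aligned}$$
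At time $\Theta$ the initial values contribute at most $\varepsilon^{2-\iota/2-1/\rho}$. This is $o(\varepsilon)$, because $1-1/\rho>\iota/2$. The $O(e^{t/4})$ term contributes $O(\varepsilon y_n(0)e^{\Theta/\rho})=o(\varepsilon)$. Finally,
$$\frac1\rho\int_0^\Theta e^{(\Theta-t)/\rho}e^t\,dt=\frac{e^\Theta(1-o(1))}{\rho-1}.$$
Hence $y_{n-1}(\Theta)=K\varepsilon(1+O(\delta))$ and $z_{n-1}(\Theta)\lesssim\delta\varepsilon$. This closes the induction.

Before $t_{n+1}$ we have $W_n\le\varepsilon^{\varphi(1)}$, and on $[t_{n+1},t_n]$ we have (6.2). These give the stated bounds on $[0,t_n]$. ∎

## 7. Proof of Theorem 1

The parameters $q,r,k_0,\epsilon_1$ are fixed, and they determine $C_0$. Choose $\delta,\rho,\epsilon_2,\tau$, in this order, as Lemma 6.1 requires, with $\rho<3^{1-2s}$. Then choose $n_0$ and $T$ by Proposition 4.1.

For $M>n_0+1$ and $\beta\in[-1,1]$, let $u^{M,\beta}$ be the smooth solution with datum (4.1), where
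$$b(0)=B^*\ \text{ on cells }n_0,\dots,M-1,\qquad b(0)=B^*+\beta K\varepsilon E\ \text{ on cell }M.$$
Since $w^{n_0}(0)=0$ and $\|\dot w^{n_0}\|\lesssim\rho^{n_0}$, we can decrease $T$, independently of $M$ and $\beta$, so that $W_{n_0}\le\tau$.

As $M\to\infty$, these data converge in $H^s$, uniformly in $\beta$, to a single function $u_0$. It is given by (4.1) with $M=\infty$ and $b(0)=B^*$. It is as close to $g_0$ as we wish if $\epsilon_1$ is small and $n_0$ is large.

By (2.10), (4.2) and Arzelà–Ascoli, all the $u^{M,\beta}$ lie in one compact subset of $C([0,T];H^s\cap\mathcal A)$. Along a subsequence, $u^{M,\pm1}$ converge to solutions $u^\pm$ with datum $u_0$. This proves property 1.

Fix a large $n$ and let $M\ge n$. Apply Lemma 6.1 to $u^{M,1}$, and to $u^{M,-1}$ with every $y_l$ replaced by $-y_l$. At the earlier of the two times $t_n$, the two values of $y_n$ differ by at least $\delta-\delta^2$. At that time both solutions satisfy $w^n=y_nE+O(\delta^2)$ with $|y_n|\le\delta$. The $J$ component of $E$ at $k_{2n}$ is $-4\mu$. Hence both satisfy
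$$|b_{k_{2n}}|^2=I^*_{k_{2n}}-4\mu y_n+O(\delta^2+\tau).$$
For $\delta$ small we conclude, in the original time variable, that
$$\max_{0\le t\le T_n/\mu}\Big|\,|\widehat{u^{M,1}}(t,k_{2n})|^2-|\widehat{u^{M,-1}}(t,k_{2n})|^2\Big|\ge\frac{\mu\delta\rho^n}{L_{2n}}.$$
The right side does not depend on $M$, so the inequality passes to $u^\pm$. Since $T_n\to0$, this proves property 2.

Finally, the sets $\{u^{M,\beta}:|\beta|\le1\}$ are compact and connected. A further subsequence converges in the Hausdorff metric to a connected set of solutions with datum $u_0$. This set contains $u^\pm$, and all its elements have property 1. Its restriction to any $[0,T']$ is connected and has at least two points, so it has the cardinality of the continuum. ∎

**Remark.** The data satisfy $\sum(1+|\xi|)^s|\hat u_0(\xi)|<\infty$, and their approximations converge in this norm. So the same failure occurs for Hölder data of any exponent below $\frac12$, and for data in every Fourier–Lebesgue space $\mathcal FL^{s,p}$ with $s<\frac12$.
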